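\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{label=(\alph*),leftmargin=20pt}
\renewcommand{\Pr}{\mathbb P}
\newcommand{\Ex}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\fH}{\mathfrak H}
\newcommand{\bH}{\overline H}
\newcommand{\e}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\PL}{\mathrm R}
\newcommand{\sd}{\mathsf d}
\newcommand{\cdrp}{\mathsf{CDRP}}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1.}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\KL}{KL}

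\title[Temperature chaos exponent of the CDRP]{The temperature chaos exponent of the continuum directed random polymer}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the continuum directed random polymer ($\cdrp$) at two large inverse temperatures $\beta_1\le\beta_2$ in the same white noise. We prove that it passes from stability to chaos at $\beta_2-\beta_1=\beta_2^{1/3+o(1)}$. Below this scale the two free energy fields converge to the same directed landscape, and the two paths to the same geodesic. Above it they converge to independent landscapes and independent geodesics. For a polymer of length $T$ at a temperature of order one, the threshold is the temperature change $T^{-1/6+o(1)}$ predicted by Fisher and Huse. The question of the sharp exponent for the $\cdrp$ was posed by Ganguly, Ginsburg and Himwich, who proved independence when $\beta_2/\beta_1\to\infty$. As part of the proof, we bound the energy fluctuations of a stationary polymer by $T^{1/2}$ up to logarithms.
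\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background and motivation}
A directed polymer of length $T$ in dimension $1+1$ is expected to have free energy fluctuations of order $T^{1/3}$ and to wander a distance $T^{2/3}$. For the $\cdrp$ of Alberts, Khanin and Quastel \cite{AKQ1,AKQ2} this picture has been established. The one-point law was found in \cite{ACQ}. Das and Zhu \cite{DZ} proved tightness of the rescaled paths, and reduced their convergence to that of the KPZ sheet. Wu \cite{Wu} then proved that the free energy converges to the directed landscape of \cite{DOV}. So at any low temperature the polymer follows a geodesic of a directed landscape.

These results do not say whether the polymer keeps the same route when the temperature changes and the environment does not. Fisher and Huse \cite{FH} argued that it does not. In their picture the energy and the entropy each fluctuate by $T^{1/2}$, and these fluctuations cancel in the free energy down to order $T^{1/3}$. A relative change $\delta$ of the temperature spoils the cancellation by $\delta T^{1/2}$. The route should therefore change once $\delta\gg T^{-1/6}$, and not before. This is called \emph{temperature chaos}; see \cite{SY,dSB} for further nonrigorous work. The $\cdrp$ of unit length at inverse temperature $\beta$ has effective length $T=\beta^4$, so the predicted critical increment of $\beta$ is $\beta^{1/3}$.

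Most rigorous results concern perturbations of the disorder, where fresh randomness is available. Chatterjee \cite{Cha} related disorder chaos to superconcentration. Ganguly and Hammond \cite{GH} located the transition for the overlap of geodesics in Brownian last passage percolation, and noise sensitivity of passage times is studied in \cite{AHT}. The closest work to ours is that of Ganguly, Ginsburg and Himwich \cite{GGH}. They showed that the $\cdrp$ free energies at $\beta_1$ and $\beta_2$ converge to independent landscapes when $1\ll\beta_1\ll\beta_2$. They also conjectured the sharp exponent, following the Fisher--Huse prediction \cite[Conjecture 1.6]{GGH}.

This paper determines that exponent.
\begin{enumerate}
\item Below the scale $\beta^{1/3}$, the two temperatures give the same limiting landscape (Theorem \ref{t:main}(a)).
\item Above it, they give independent landscapes (Theorem \ref{t:main}(b)). This includes every fixed ratio $\beta_2/\beta_1>1$, and ratios tending to $1$ polynomially fast.
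\item The polymer paths undergo the same transition (Theorem \ref{t:path}).
\end{enumerate}

\subsection{The model and the main results}
Let $\xi$ be a space-time white noise and $p$ the heat kernel. Let $\cZ_\beta(x,s;y,t)$ solve
\[
\partial_t\cZ_\beta=\tfrac12\partial_{yy}\cZ_\beta+\beta\cZ_\beta\,\xi,\qquad \cZ_\beta(x,s;\cdot,s)=\delta_x .
\]
We use the positive version from \cite{AJRS}, which is continuous in all five parameters. Given $\xi$, the $\cdrp$ from $(x,s)$ to $(y,t)$ is the Markov bridge with transition kernels $\cZ_\beta$. Set
\[
\fH_\beta(x,s;y,t):=2^{1/3}\beta^{-4/3}\Big[\log\cZ_\beta\big(2^{1/3}\beta^{2/3}x,s;2^{1/3}\beta^{2/3}y,t\big)+\tfrac{\beta^4(t-s)}{24}\Big].
\]
By \cite[Theorem 1.5]{Wu} and scaling, $\fH_\beta$ converges in law to the directed landscape $\cL$ as $\beta\to\infty$, uniformly on compact subsets of $\{s<t\}$. Joint limits below are in this topology.

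\begin{theorem}[Temperature chaos exponent]\label{t:main}
There is a constant $C_0$ with the following property. Let $\beta_1\le\beta_2$ both tend to infinity, and define $\fH_{\beta_1},\fH_{\beta_2}$ from the same noise.
\begin{enumerate}
\item If $\beta_2-\beta_1\le\beta_2^{1/3}(\log\beta_2)^{-C_0}$, then $(\fH_{\beta_1},\fH_{\beta_2})$ converges in law to $(\cL,\cL)$.
\item If $\beta_2-\beta_1\ge\beta_2^{1/3}\exp((\log\log\beta_2)^6)$, then $(\fH_{\beta_1},\fH_{\beta_2})$ converges in law to a pair of independent directed landscapes.
\end{enumerate}
In particular, for $\beta_2=\beta_1+\beta_1^\alpha$, the first conclusion holds if $\alpha<1/3$ and the second if $\alpha>1/3$.
\end{theorem}

Let $X_\beta$ be the $\cdrp$ from $(0,0)$ to $(0,1)$, and put $L_\beta:=2^{-1/3}\beta^{-2/3}X_\beta$. Let $\Gamma$ be the geodesic of $\cL$ between the same points.

\begin{theorem}[Paths]\label{t:path}
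Sample $X_{\beta_1}$ and $X_{\beta_2}$ independently given $\xi$. In case (a) of Theorem \ref{t:main}, the annealed law of $(L_{\beta_1},L_{\beta_2})$ on $C([0,1])^2$ converges to that of $(\Gamma,\Gamma)$. In case (b) it converges to that of two independent copies of $\Gamma$.
\end{theorem}

\begin{remark}
We do not treat the subpolynomial window between (a) and (b). In particular, we prove nothing about the limit at $\beta_2-\beta_1=c\beta_2^{1/3}$.
\end{remark}

\subsection{Proof Ideas}
After rescaling, we compare inverse temperatures $1$ and $1-\delta$ for a polymer of length $T$.

For stability we need the $T^{1/2}$ bound on the energy. Let $h_t$ and $g_t$ be the forward and backward free energy profiles of a stationary polymer. The pair $(h_t,g_t)$ is Markov in both time directions, and its noise acts only on $h_t-g_t$. The polymer density $\mu_t\propto e^{h_t+g_t}$ has no martingale part. Two expressions for the energy can be combined so that only $\iint\mu_t\,(\partial_x(h_t-g_t))^2$ remains, and this term is a sum of forward and backward martingales up to a small error. We do the computation in the O'Connell--Yor polymer \cite{OY}. The martingale decomposition is that of Lyons and Zheng \cite{LZ}. Its use for quadratic terms goes back to \cite{GoJ,GuJ}, and to \cite{JM} for this polymer.

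For chaos we first show that the two polymers rarely meet. In each short time slab we perturb the noise near the first polymer, in a way that leaves its profile at the end of the slab exactly unchanged. The variables dual to these perturbations are orthogonal, so their sum has size $T^{1/2}$. Its covariance with the second free energy is about $\delta$ times the overlap. Hence the overlap is at most about $T^{5/6}/\delta$. A relative entropy bound controls the errors.

To pass from small overlap to independence, we show that the free energy has little weight in Wiener chaoses of order much below $T^{1/3}$. Here we follow the plan of Garban, Pete and Schramm \cite{GPS} for percolation, with a differential inequality in the spirit of \cite{TV}.

\subsection*{Outline}
Section \ref{s:tools} collects tail estimates. Section \ref{s:stab} proves stability, Section \ref{s:over} the overlap bound, and Section \ref{s:noise} the bound on low chaoses. The theorems are deduced in Section \ref{s:end}. Two technical lemmas are proved in Appendix \ref{s:app}.

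\section{Tail results for the KPZ equation and the $\cdrp$}\label{s:tools}

The parameter $T$ is large. The letters $C,c$ denote positive constants and $\PL$ denotes a factor $(\log T)^C$; all may change between appearances. We set
\[
\Lambda:=\exp((\log\log T)^5).
\]
For deterministic $B$, we write $A\prec B$ or $A=O_\prec(B)$ if for every $D$ there is $C$ such that $\|A\|_q\le(\log T)^CB$ for $q=(\log T)^D$, uniformly in all other parameters. Then $|A|\le\PL B$ outside an event of probability $e^{-q}$. This relation is preserved by products, integrals, conditional expectations and maxima of polynomially many variables. A quantity is \emph{negligible} if it is $O(T^{-D})$ for every $D$. We write w.o.p.\ for ``outside an event of negligible probability''.

Put $H_\beta=\log\cZ_\beta$ and $\bH_\beta=\log(\cZ_\beta/p)$, omitting the subscript when $\beta=1$. For a point-to-point polymer $X$, we write $F$ for its free energy, $\mu$ for its quenched law and $\mu_t$ for the density of $X_t$. The symbols $\Pr,\Ex,\|\cdot\|_q$ are annealed.

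The Malliavin derivative of $F$ is $D_{z,t}F=\beta\mu_t(z)$, and $D_I$ is its restriction to times in $I$. With $\xi'$ an independent noise, put $\xi_\vt=\xi\cos\vt+\xi'\sin\vt$. The Ornstein--Uhlenbeck semigroup is $P_sf=\Ex[f(\xi_\vt)\mid\xi]$, where $\cos\vt=e^{-s}$. It satisfies
\begin{equation}\label{e:ou}
-\tfrac{d}{ds}\Cov(f,P_sg)=e^{-s}\,\Ex\langle Df,P_sDg\rangle .
\end{equation}

\begin{proposition}\label{p:in}
Let $\tau=t-s$ and $q\ge1$.
\begin{enumerate}
\item Jointly in $\beta$, the law of $\bH_\beta$ is invariant under translations, shears, reflection and time reversal. Diffusive scaling turns $(\beta,\tau)$ into $(\lambda\beta,\lambda^{-4}\tau)$. For $x\le x'$, the function $y\mapsto H(x',s;y,t)-H(x,s;y,t)$ is nondecreasing.
\item For $\tau\ge1$ and any interval $I$,
\[
\|\bH(x,s;y,t)+\tfrac\tau{24}\|_q\le Cq^{2/3}\tau^{1/3},\qquad \|\osc_I\bH(x,s;\cdot,t)\|_q\le Cq^{2/3}|I|^{1/2}.
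\]
\item For $\tau\le1$, $\|\bH(x,s;y,t)\|_q\le Cq^{2/3}\tau^{1/4}$.
\item The polymer from $(0,s)$ to $(0,t)$ satisfies $\|\sup|X|\|_q\le Cq^{1/2}\tau^{2/3}$ for $\tau\ge1$.
\item For $\lambda>0$ there is a coupling $(f^-,f^+)$ of two-sided Brownian motions with drifts $-\lambda,\lambda$ which is jointly invariant, up to height shifts, for the KPZ equation. In it, $f^-|_{[0,\infty)}$ is independent of $f^+|_{(-\infty,0]}$.
\end{enumerate}
\end{proposition}

Part (a) is in \cite{AJRS}. Parts (b) and (c) are \cite[Propositions 2.2 and 2.3]{DZ}, which rest on \cite{CGH,DG}; a union bound covers $|I|>\tau^{2/3}$. Part (d) is \cite[Corollary 3.5]{DZ}. Part (e) is the case $k=2$ of \cite[Theorem 1.1]{GRSS}, and the independence is visible in the explicit formula there.

We record three consequences. First, an increment $\Delta$ of $\bH$ over a distance $u$ satisfies, for $\tau\ge1$,
\begin{equation}\label{e:exp}
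\|e^{|\Delta|}\|_q\le C\exp(Cq^2|u|^{3/2}).
\end{equation}
Second, the monotonicity in (a) bounds the oscillation of $H$ on a square by its oscillations on the sides. So on a square of side $r\le\tau^{2/3}$, the oscillation of $\bH$ in $(x,y)$ has $L^q$ norm at most $Cq^{2/3}r^{1/2}$. A union bound gives, for $1\le\tau\le T$,
\begin{equation}\label{e:sup}
\sup_{x\in\R,\,|y|\le T^3}\frac{|\bH(x,s;y,t)+\tau/24|}{1+|x-y|\tau^{-2/3}}\prec\tau^{1/3}.
\end{equation}
Third, for a Borel set $\mathsf A$ of paths, $\cZ\mu(\mathsf A)$ has the chaos expansion of $\cZ$ with the Brownian bridge restricted to $\mathsf A$. This is clear for cylinder sets and extends by a monotone class argument. Hence $\cZ\mu(\mathsf A)$ depends only on the noise in the region that paths of $\mathsf A$ can visit. We call this \emph{locality}.

\begin{lemma}[Short slabs]\label{l:slab}
Suppose $t-s\le\e^4$, and write $\cZ_\beta/p=1+\sum_{k\ge1}\beta^kI_k$ for the chaos expansion. If $q\e\le c$ and $0\le\beta\le2$, then $e^{\pm\bH_\beta}$ and $\|D\bH_\beta\|_{L^2(\R^2)}$ have $L^q$ norms at most $C$. Suppose also that $\e\le\Lambda^{-1}$, $\delta\le1$ and $0\le\vt\le\e\delta$. Let $\bH^\pm$ correspond to inverse temperature $1\pm\delta$ and noise $\xi_{\pm\vt}$. Then
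\[
\bH,\bH^\pm\prec\e,\qquad \bH-\bH^-=\delta I_1(\xi_{-\vt})+O_\prec(\e^2\delta),\qquad \bH^++\bH^--2\bH\prec\e^2\delta^2 .
\]
\end{lemma}
\begin{proof}
We have $\|I_k\|_2\le(C\e)^k$, so $\|I_k\|_q\le(C\sqrt q\,\e)^k$ by hypercontractivity. Each application of $D$ or $\partial_\vt$ to $I_k(\xi_\vt)$ costs at most a factor $k$. Negative moments of $\cZ_\beta/p$ come from Proposition \ref{p:in}(c). Now differentiate $\log(1+\sum_k(1+r\delta)^kI_k(\xi_{r\vt}))$ once and twice in $r\in[-1,1]$.
\end{proof}

The next lemma lets us evaluate estimates at the random position of a polymer.

\begin{lemma}[Transfer]\label{l:tr}
Let $X$ be a polymer on $[0,\tau]$ with $1\le\tau\le T$. Let $0\le u<u'\le\tau$, and suppose the nonzero gaps among $0,u,u',\tau$ are at least $1/T$. Let $W(x,y)$ be any random field, with $X$ sampled from $\mu$ given $W$ and the noise. If $W(x,y)\prec B$ uniformly in $x,y$, then $W(X_u,X_{u'})\prec B$.
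\end{lemma}
\begin{proof}
By shear we may take the endpoints to be $0$. Let $m=e^U$ be the quenched density of $(X_u,X_{u'})$; a coordinate which is an endpoint is dropped. Apply Jensen's inequality on the square of side $T^{-1/2}$ centered at $(x,y)$. It gives $m(x,y)\le T\exp(U(x,y)-\operatorname{avg}U)$. The heat kernels contribute $O(1)$ to the exponent. So \eqref{e:exp} and Proposition \ref{p:in}(c) give $\|m(x,y)\|_4\le CT$.

Now $\|m\|_2\le\|m\|_1^{1/3}\|m\|_4^{2/3}$ and $\Ex\sup|X|^6\le CT^4$. H\"older's inequality yields $\iint\|m\|_2\le T^C$. Hence $\Ex|W(X_u,X_{u'})|^q\le T^C\sup\|W(x,y)\|_{2q}^q$, which suffices for $q\ge\log T$.
\end{proof}

\begin{lemma}\label{l:basic}
Consider a polymer on $[0,\tau]$, $\tau\le T$, and an interval $I\subset[0,\tau]$ with $|I|\ge1$.
\begin{enumerate}
\item If two white noises agree outside $I\times\R$, their free energies differ by $O_\prec(|I|^{1/3})$.
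\item $\|D_IF\|^2_{L^2(\R^2)}\prec|I|$. Replacing $\xi$ by $\xi_\vt$ on $I\times\R$ changes $F$ by $O_\prec(\vt|I|^{1/2})$.
\item If both endpoints are $0$, then $\osc_IX\prec|I|^{2/3}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Enlarging $I=[u,u']$ slightly, we may apply Lemma \ref{l:tr}.

(a) Mark the second noise by a check, and let $W$ be the difference of the two fields $\bH(\cdot,u;\cdot,u')$. By Jensen's inequality,
\begin{equation}\label{e:jen}
\Ex^{\check\mu}W(X_u,X_{u'})\le F-\check F\le\Ex^\mu W(X_u,X_{u'}).
\end{equation}
Now use Proposition \ref{p:in}(b).

(b) Given $q$, cut $I$ into slabs of length about $q^{-5}$. On a slab, $DF$ is the $\mu$-average of $D\bH$ between the entry and exit points. Lemmas \ref{l:slab} and \ref{l:tr} bound its squared norm by $C$ in $L^q$. Summing gives the first claim. For the second, differentiate in $\vt$ and use that $\partial_\vt\xi_\vt$ is a white noise independent of $\xi_\vt$.

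(c) By Proposition \ref{p:in}(d), shear and transfer, $X$ stays within $O_\prec(|I'|^{2/3})$ of its chord over any interval $I'$ with $|I'|\ge1$. Take nested intervals of doubling lengths from $I$ up to $[0,\tau]$. Consecutive chord slopes differ by $O_\prec(|I'|^{-1/3})$, and the last slope is $0$.
\end{proof}

\section{Energy fluctuations and stability}\label{s:stab}

This section proves the following statement.

\begin{proposition}\label{p:stab}
There is $C_0$ such that, if $0\le1-\beta\le T^{-1/6}(\log T)^{-C_0}$, then
\[
T^{-1/3}\Big[\bH(0,0;0,T)-\bH_\beta(0,0;0,T)+\tfrac{(1-\beta^4)T}{24}\Big]\to0\quad\text{in probability.}
\]
\end{proposition}

We work with a stationary polymer on a long circle. Let $L\in[T^2,64T^2]$, and let $\cZ^{\rm per}_\beta$ be the kernel on $\R$ for a white noise of spatial period $L$. Independently, let $h,g$ be independent Brownian motions on $[0,L]$ conditioned on $h(L)+g(L)=0$. Extend them to $\R$ with periodic increments, so that $S:=h+g$ is periodic. Define
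\[
F(\beta,\gamma):=\log\int_0^L\!dy\int_\R dx\;e^{\gamma h(x)}\cZ^{\rm per}_\beta(x,0;y,T)\,e^{\gamma g(y)},\qquad J:=F-\gamma\,\partial_\gamma F .
\]
Up to its infinite deterministic part, $\partial_\beta F$ is the quenched mean energy.

\begin{proposition}[Energy fluctuations]\label{p:en}
At $(\beta,\gamma)=(1,1)$, the variable $\frac34\partial_\beta F-J$ is within $O_\prec(T^{1/2})$ of its mean.
\end{proposition}

Let $\omega$ be the $L$-periodic function equal on $[-L/2,L/2]$ to
\[
T^{1/3}(\log T)^{C_1}\big(1-|x|T^{-2/3}\log^2T\big)_+ .
\]
Let $F^j$ be $F$ with $\omega(\cdot-j)$ added to both $h$ and $g$. Let $j_*$ be the integer part of the maximizer of $S$ in $[0,L)$. The next lemma is proved in Appendix \ref{s:app}.

\begin{lemma}\label{l:per}
Let $\beta\in[\frac12,1]$ and $\gamma\in[\frac14,2]$.
\begin{enumerate}
\item $F(\beta,\gamma)-\gamma\max S+\beta^4T/24\prec T^{1/3}$.
\item If $C_1$ is large, there is a white noise on $\R^2$, not depending on $\beta$, for which
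\[
F^{j_*}(\beta,\beta)=\beta\big(\max S+2\omega(0)\big)+\bH_\beta(0,0;0,T)+o(T^{1/3})\quad\text{in probability.}
\]
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Proposition \ref{p:stab}]
Take $L=T^2$. Convexity in $\gamma$ gives
\[
2F(\beta,\gamma)-F(\beta,2\gamma)\le J\le2F(\beta,\gamma/2)-F(\beta,\gamma).
\]
So $J+\beta^4T/24\prec T^{1/3}$ at $\gamma=\beta\in[\frac12,1]$, by Lemma \ref{l:per}(a). Moreover
\[
\beta^2\frac d{d\beta}\frac{F(\beta,\beta)}\beta=\tfrac43\big(\tfrac34\beta\,\partial_\beta F-J\big)+\tfrac13J .
\]
By Proposition \ref{p:en} and scaling, the right side is within $O_\prec(T^{1/2})$ of its mean. Integrating, $G:=F(1,1)-F(\beta,\beta)/\beta$ satisfies $G-\Ex G\prec(1-\beta)T^{1/2}$.

The variable $G$ does not change when constants are added to $h,g$. Modulo constants, adding $\omega(\cdot-j)$ is a Cameron--Martin shift whose density has $L^2$ norm at most $\exp(C(\log T)^{2C_1+2})$. Use $D=2C_1+3$ in the definition of $\prec$, and a union bound over the integers $j\in[0,L)$. This gives $|G^{j_*}-\Ex G|\le\PL(1-\beta)T^{1/2}$ w.o.p., which is $o(T^{1/3})$ if $C_0$ is large.

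By Lemma \ref{l:per}(b), $\bH-\bH_\beta/\beta$ is therefore within $o(T^{1/3})$ of a deterministic number. After centering by $-T/24$ and $-\beta^3T/24$ and dividing by $T^{1/3}$, its two terms have the same limit law. This identifies the number and proves the claim.
\end{proof}

\subsection{Proof of Proposition \ref{p:en}}
We prove the estimate for a discretization with integer parameter $\theta\to\infty$, at fixed $T$. In this subsection $\prec$ refers to the upper limit of moments as $\theta\to\infty$.

\step1 \emph{The discrete model.} Let $N=\lfloor\theta L\rfloor$. Let $(B_n)_{n\in\mathbb Z}$ be $N$-periodic, with independent Brownian motions in one period. Sums over $n$ run over one period. On $[0,\theta T]$ solve
\begin{align*}
dh_n&=(a_n-\theta)\,dt+dB_n,& a_n&:=\theta e^{h_{n-1}-h_n},\\
-dg_n&=(b_{n+1}-\theta)\,dt+dB_n,& b_n&:=\theta e^{g_n-g_{n-1}},
\end{align*}
the first forward and the second backward in time. The data $a_n(0),b_n(\theta T)$ are periodic and independent of $B$. In one period they are i.i.d.\ Gamma$(\theta+\frac12)$, conditioned on $\prod a_n=\prod b_n$. We normalize $h_0(0)=g_{\lfloor\theta^2T\rfloor}(\theta T)=0$. Under $\mathbf E_n$, let $X$ be a rate $\theta$ Poisson walk ending at $n$. Put
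\[
e^{F_\theta(\beta,\gamma)}:=\frac1\theta\sum_n\mathbf E_n\exp\Big(\gamma h_{X_0}(0)+\beta\int_0^{\theta T}dB_{X_t}(t)-\tfrac{\beta^2\theta T}2+\gamma g_n(\theta T)\Big).
\]

Change variables by $(n,t)\mapsto((n-\theta t)/\theta,\,t/\theta)$. The boundary data converge to $(h,g)$, since $\log(a_n/\theta)$ has mean $O(\theta^{-2})$ and variance $\sim1/\theta$. Given these data, expand $e^{F_\theta}$ in Wiener chaos. By the local limit theorem, each term converges to the corresponding term of $e^F$. The transition probabilities modulo $N$ are at most $C(\theta t)^{-1/2}$, so the $k$-th term has $L^2$ norm at most $C^k(k!)^{-1/4}$, with $C$ depending on $T$ and the data. This is the usual intermediate disorder argument \cite{AKQ2,Nica,CGS}. The $k$-th term is homogeneous of degree $k$ in $\beta$, and the bounds are locally uniform in $\gamma$. Hence $(F_\theta,\partial_\beta F_\theta,\partial_\gamma F_\theta)$ converges in law to $(F,\partial_\beta F,\partial_\gamma F)$. By Fatou's lemma it suffices to prove the estimate for $F_\theta$, with any deterministic centering.

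\step2 \emph{Two families of Brownian motions.} The common value of $\prod a_n$ and $\prod b_n$ is conserved. Given it, the density $e^{-\sum a_n}$ in the coordinates $\log a_n$ is invariant. Indeed, write the drift of $h_n$ as $\frac12(a_n-a_{n+1})+\frac12(a_n+a_{n+1})-\theta$. The first part is reversible for this density and the rest is divergence free. Time reversal changes the sign of the second part. The same holds for $g$. Hence
\[
d\check B_n:=dB_n+(a_n-a_{n+1})\,dt,\qquad d\hat B_n:=dB_n+(b_{n+1}-b_n)\,dt
\]
define standard $N$-dimensional Brownian motions. The first is one for the backward filtration of $(a,b,B)$, because $b(\theta T)$ is independent of $(a,B)$ given the conserved product. Symmetrically, the second is one for the forward filtration.

The law of $(a(t),b(t))$ does not depend on $t$. So $\sigma_n:=a_n+b_n$ are i.i.d.\ Gamma$(2\theta+1)$. They are independent of $r_n:=\log(b_n/a_n)$, which are i.i.d.\ conditioned on having sum zero. Any half of the $r_n$ has bounded density with respect to the i.i.d.\ law.

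The process $r_n$ has finite variation, and $\log\sigma_n$ differs from $B_{n-1}-B_n$ by a finite variation process. Put $\bar\sigma_n=\sigma_n-2\theta-1$, and define commuting operators $\sd_nf:=\bar\sigma_nf-\sigma_n\partial_{\sigma_n}f$. For smooth functions $f_n$ of $(\sigma,r)$,
\[
\int_0^{\theta T}\sum_n(\sd_{n+1}-\sd_n)f_n\,dt=\sum_n\int f_n\,d\hat B_n-\sum_n\int f_n\,d\check B_n ,
\]
where the It\^o integrals are forward and backward respectively. To check this, note that $d\hat B_n-d\check B_n=(\sigma_{n+1}-\sigma_n)dt$, and that the two It\^o corrections add up to $-[f_n,B_n]$. The Burkholder--Davis--Gundy inequality and stationarity give
\begin{equation}\label{e:lz}
\Big\|\int_0^{\theta T}\sum_n(\sd_{n+1}-\sd_n)f_n\,dt\Big\|_q\le Cq\sqrt{\theta T}\,\Big\|\Big(\sum_nf_n^2\Big)^{1/2}\Big\|_q .
\end{equation}

The law of the polymer modulo $N$ at time $t$ is $\mu_n\propto e^{h_n+g_n}$. It is a function of $r$, since $\mu_n/\mu_{n-1}=e^{r_n}$. The walk $\log\mu_n$ oscillates by at most $1$ on every run of $\theta/m$ sites, outside probability $CLme^{-cm}$. Therefore
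\begin{equation}\label{e:max}
\theta\max_n\mu_n\prec1 .
\end{equation}

\step3 \emph{Two formulas for the energy.} The flux from $n-1$ to $n$ is
\[
j_n=\mu_na_n=\mu_{n-1}b_n=\kappa_n\sigma_n,\qquad\kappa_n:=\frac{\mu_n+\mu_{n-1}}{4\cosh^2(r_n/2)} .
\]
Let $\mathcal U:=\sum_n\int\mu_n\,dB_n=\partial_\beta F_\theta+\theta T$. Express $dB_n$ through $d\check B_n$ and through $d\hat B_n$, sum by parts, and average. We get
\begin{equation}\label{e:U1}
\mathcal U=M+\int\sum_nj_n(\cosh r_n-1)\,dt,\qquad M:=\tfrac12\sum_n\int\mu_n(d\check B_n+d\hat B_n).
\end{equation}
By \eqref{e:max}, $M\prec T^{1/2}$.

Next follow $h_{X_t}(t)$ and $-g_{X_t}(t)$ along the polymer. At a jump to $n$ they change by $-\log(a_n/\theta)$ and $-\log(b_n/\theta)$. Taking quenched expectations and averaging gives
\begin{equation}\label{e:U2}
\mathcal U=\mathcal B+\int\Big[\theta+\sum_nj_n\Big(\log\frac{\sqrt{a_nb_n}}\theta-1\Big)\Big]dt .
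\end{equation}
Here $\mathcal B$ is half the quenched mean increment of $(h-g)_{X_t}(t)$ over $[0,\theta T]$. Since $h_n+g_n=F_\theta+\theta T/2+\log(\theta\mu_n)$,
\[
\mathcal B=F_\theta-\partial_\gamma F_\theta+\tfrac{\theta T}2+\tfrac12\sum_{t\in\{0,\theta T\}}\sum_n\mu_n\log(\theta\mu_n).
\]
The last term is $O_\prec(1)$, by \eqref{e:max} and the entropy bound $\log N$.

Subtract a quarter of \eqref{e:U1} from \eqref{e:U2}, and use $\sum\kappa_n\cosh^2(r_n/2)=\frac12$. This yields
\begin{gather*}
\tfrac34\mathcal U-\mathcal B+\tfrac14M=\int\sum_n\kappa_n\Phi(\sigma_n,r_n)\,dt,\\
\Phi(\sigma,r):=\sigma\log\tfrac\sigma{2\theta}-\sigma+2\theta\cosh^2\tfrac r2-\sigma\log\cosh\tfrac r2-\tfrac\sigma2\sinh^2\tfrac r2 .
\end{gather*}
The variables $\bar\sigma$ and $r$ have sizes $\theta^{1/2}$ and $\theta^{-1/2}$. In the expansion of $\Phi$ the terms $\theta r^2$ cancel:
\[
\Phi=\frac{\bar\sigma^2}{4\theta}+\frac{\bar\sigma}{2\theta}-\frac{\bar\sigma^3}{24\theta^2}-\frac{\bar\sigma r^2}4+O(\theta^{-1})
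\]
in every $L^q$. Since $\sd^21=\bar\sigma^2-\sigma$, this can be written as
\begin{equation}\label{e:Phi}
\Phi=\tfrac12\cosh^2\tfrac r2+\frac{\sd^21}{4\theta}+\frac{\sd w}\theta+\frac\rho\theta,\qquad w:=-\frac{\bar\sigma^2-2\theta}{24\theta}-\frac{\theta r^2-2}4 .
\end{equation}
Here $w$ and $\rho$ are functions of $(\sigma,r)$ bounded in every $L^q$, and $\Ex w\to0$.

\step4 \emph{The four terms.} The first term of \eqref{e:Phi} contributes the constant $\theta T/4$.

For the last two we use a law of large numbers. Suppose $\theta c_n$ is bounded and $\theta(c_{n+1}-c_n)\to0$ in every $L^q$. Suppose $u_n$ is a function of $(\sigma_n,r_n)$ bounded in every $L^q$. Then $\sum c_n(u_n-\Ex u_n)\to0$ in every $L^q$, as one sees by summing over blocks of a large fixed length. This applies to $c_n=\kappa_n$, and $\sum\kappa_n\to\frac12$. So the term $\rho/\theta$ contributes a constant plus $o(1)$.

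For the term $\sd w/\theta$, write
\[
\sd_n=\frac1\theta\sum_{k=1}^\theta\sd_{n+k}-\sum_{k=0}^{\theta-1}\Big(1-\frac k\theta\Big)(\sd_{n+k+1}-\sd_{n+k}).
\]
The first part contributes $o(1)$, by the law of large numbers with $c_n=\kappa_n\theta^{-1}\sum_{k=1}^\theta\bar\sigma_{n+k}$. The second has the form \eqref{e:lz} with $\sum f_n^2\le\sum\kappa_n^2w_n^2\prec\theta^{-1}$. It contributes $O_\prec(T^{1/2})$.

The remaining term is $\frac1{4\theta}\sum_{n,n'}K(n,n')\,\sd_n\sd_{n'}1$, where $K=\operatorname{diag}(\kappa)$. Let $\Delta$ be the discrete Laplacian on $(\mathbb Z/N)^2$. Put $m=\theta^2T$ and $\mathcal G=\int_0^me^{u\Delta}K\,du$, so that $K=e^{m\Delta}K-\Delta\mathcal G$. The one-dimensional heat kernel $p_u$ is at most $Cu^{-1/2}$ for $u\le m$. Hence $\|e^{m\Delta}K\|_{\ell^2}\le Cm^{-1/2}$, and
\[
\|\nabla\mathcal G\|_{\ell^2}^2\le\int_0^m\sum_{n,n'}\kappa_n\kappa_{n'}p_u(n-n')^2du\le C\int_0^m\min\Big(\frac{\|\kappa\|^2_{\ell^2}}{\sqrt u},\frac1u\Big)du\le C\big(\theta\|\kappa\|_{\ell^2}^2+\log T\big).
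\]
Condition on $r$. The part coming from $e^{m\Delta}K$ is a centered quadratic form in the independent variables $\sigma_n$. It is $O_\prec(m^{-1/2})$ at each time, so its time integral is $O_\prec(T^{1/2})$. The part coming from $-\Delta\mathcal G$ has the form \eqref{e:lz}, with
\[
f_n=\frac1{2\theta}\sum_{n'}\big(\mathcal G(n+1,n')-\mathcal G(n,n')\big)\bar\sigma_{n'},\qquad\sum_nf_n^2\prec\theta^{-1}.
\]
It too contributes $O_\prec(T^{1/2})$. This proves the proposition. \qed

\section{Overlap of polymers at different temperatures}\label{s:over}

\begin{proposition}\label{p:over}
Let $\beta=1-\delta\ge\Lambda^{-3}$, $\delta\ge\Lambda^{20}T^{-1/6}$ and $0\le\vt\le\Lambda T^{-1/6}$. Let $\mu$ and $\mu^-$ be polymer measures on $[0,T]$ for $(1,\xi)$ and $(\beta,\xi_{-\vt})$, with arbitrary endpoints of size $O(T^{2/3})$. Then
\[
\Ex\int_0^T\!\!\int_\R\mu_t(x)\mu_t^-(x)\,dx\,dt\le\PL\,T\Lambda^{-4}.
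\]
\end{proposition}

\begin{proof}
Put $\e=\Lambda^{-10}$ and $\eta=\e^4$, so that $\vt\le\e\delta$. Choose $t_0\in[T^{4/5},T^{4/5}+\eta]$. Let $t_k=t_0+k\eta$ for $0\le k\le n$, where $n=\lfloor(T-3T^{4/5})/\eta\rfloor$.

Sample $X\sim\mu$ and $X^-\sim\mu^-$ independently given the noises. Let $h_u(y)$ and $h_u^-(y)$ be the free energies from their starting points to $(y,u)$. Define $h^+$ like $h$, but for $(1+\delta,\xi_\vt)$. Both polymers stay in $[-T^{3/4},T^{3/4}]$ w.o.p. Whenever we evaluate an estimate at a sampled position, we use Lemma \ref{l:tr} and insert the indicator of this interval. The resulting errors are negligible.

Let $u\ge t_0$, $|z|\le2T^{3/4}$, $z'\in\R$ and $q=(\log T)^D$. By Proposition \ref{p:in}(b) and \eqref{e:exp}, the increment $\Delta$ of $h_u$ or $h_u^-$ from $z$ to $z'$ satisfies
\begin{equation}\label{e:inc}
\|\Delta\|_q\le Cq\big(|z-z'|^{1/2}+|z-z'|^2\big),\qquad\|e^{|\Delta|}\|_q\le C\exp\big(|z-z'|^2/\sqrt\eta\big).
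\end{equation}

Fix $k<n$ and $t\in[\eta/2,3\eta/4]$. For a path ending at $(y,t_k+t)$, let $(z_0,z)$ be its positions at times $t_k$ and $t_k+\eta/4$. Let $\mathbf P_y$ be their law for a Brownian motion run backward. Let $Q_{y,t}$ and $Q^-_{y,t}$ be their laws for the two polymers. Then $dQ_{y,t}/d\mathbf P_y\propto e^A$, where
\[
A=h_{t_k}(z_0)-h_{t_k}(y)+\bH(z_0,t_k;z,t_k+\tfrac\eta4)+\bH(z,t_k+\tfrac\eta4;y,t_k+t),
\]
and $A^-$ is defined likewise. By \eqref{e:inc} and Lemma \ref{l:slab}, under $\Pr\otimes\mathbf P_y$,
\begin{equation}\label{e:A}
A,A^-\prec\e,\qquad e^{|A|},e^{|A^-|}\prec1,\qquad A-A^-=v(z_0)-v(y)+\delta(I+I')+O_\prec(\e^2\delta).
\end{equation}
Here $v=h_{t_k}-h^-_{t_k}$, and $I,I'$ are the first chaos terms of the two factors, in the noise $\xi_{-\vt}$.

\step1 \emph{The two profiles are locally close.} Observe $X$ at the times $t_k$, $t_k+\eta/4$, $t_k+t$ for $k<n$, and at $t_n$. Backward in time it is a Markov chain. Its step from $(y,u')$ to time $u$ has density $\exp(h_u(z)+H(z,u;y,u')-h_{u'}(y))$. Compare this with the kernels built from $(h^-,H^-)$ and from $(h^+,H^+)$. The sum of the relative entropies, over all steps and both comparisons, telescopes to
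\[
\Ex^\mu\Big[\sum_{\rm steps}(2\bH-\bH^+-\bH^-)+\Theta_{t_0}(X_{t_0})-\Theta_{t_n}(X_{t_n})\Big],\qquad\Theta:=2h-h^+-h^- .
\]
By Lemma \ref{l:slab} the sum over steps is $O_\prec(n\e^2\delta^2)$. By Proposition \ref{p:in}(b) the boundary terms are $O_\prec(\delta^2T+T^{4/3}/t_0)$, which is smaller. Every relative entropy is nonnegative, so
\[
\frac1n\sum_k\Ex\,\KL\big(Q_{X_{t_k+t},t}\,\big\|\,Q^-_{X_{t_k+t},t}\big)\le\PL\,\e^2\delta^2 .
\]
Let $\mathcal V(y):=\inf_c\|v(z_0)-c\|_{L^{3/2}(\mathbf P_y)}$. For two densities $f,f'$ we have $|\log f-\log f'|\le2|\sqrt f-\sqrt{f'}|/\sqrt{f\wedge f'}$. Relative entropy dominates the squared Hellinger distance. So H\"older's inequality and \eqref{e:A} give $\mathcal V\le O_\prec(1)\sqrt{\KL}+O_\prec(\e\delta)$. Writing $v_k(t):=\|\mathcal V(X_{t_k+t})\|_{3/2}$, we conclude that
\begin{equation}\label{e:v}
\frac1n\sum_kv_k(t)\le\PL\,\e\delta .
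\end{equation}

\step2 \emph{Orthogonal test variables.} Fix a smooth $\phi:\R\to[0,1]$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Let $\chi=1$ on $[\eta/2,5\eta/8)$, $\chi=-1$ on $[5\eta/8,3\eta/4]$, and $\chi=0$ elsewhere. In slab $k$ define
\begin{gather*}
\zeta(z):=\frac1\e\int_0^{\eta/4}\!\!\int_\R p(z-z',\tfrac\eta4-u)\,\xi_{-\vt}(dz',t_k+du),\qquad\varphi^x(z):=\phi(z-x)\zeta(z),\\
V_k^x(y,t_k+t):=\chi(t)\,Q^-_{y,t}[\varphi^x(z)] .
\end{gather*}
We set $V_k^x=0$ for $|x|>T^{3/4}$. The field $\zeta$ is stationary and Gaussian with variance of order one, and $\sup|\varphi^x|\prec1$. By Jensen's inequality in the denominator and \eqref{e:inc}, the density of $z$ under $Q^-_{y,t}$ has $L^q$ norm at most $Cp(y-z,t-\eta/4)\exp(C|y-z|^2/\sqrt\eta)$ on the support of $\varphi^x$. Integrating in $y$ gives $\|V_k^x\|_{L^2(\R^2)}^2\prec\eta$.

Let $D^-$ denote the derivative in $\xi_{-\vt}$. The Markov property of the polymer and $\int\chi=0$ give, for every $y'$,
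\begin{equation}\label{e:null}
\langle V_k^x,D^-h^-_{t_{k+1}}(y')\rangle=\beta\Big(\int\chi\Big)\,\Ex^{\mu^-}\big[\varphi^x(X^-_{t_k+\eta/4})\,\big|\,X^-_{t_{k+1}}=y'\big]=0 .
\end{equation}
The field $V_k^x$ is adapted. Let $Z_k=Z_k(x,x')$ be the kernel of the second polymer across slab $k$, and set
\[
\psi_k^{x,x'}:=\iint V_k^x\,d\xi_{-\vt}-\langle V_k^x,D^-\log Z_k\rangle,\qquad\psi_k:=\psi_k^{X^-_{t_k},X^-_{t_{k+1}}} .
\]
The first term is $O_\prec(\sqrt\eta)$, and the second is at most $\eta\sup|\varphi^x|$. So $\psi_k\prec\sqrt\eta$ by transfer.

Gaussian integration by parts gives
\begin{equation}\label{e:ibp}
\Ex[Z_k\psi_k^{x,x'}G]=\Ex[Z_k\langle V_k^x,D^-G\rangle].
\end{equation}
By \eqref{e:null} this vanishes when $G$ is a smooth function of $h^-_{t_{k+1}}$ and of the noise outside slab $k$. Hence $Z_k\psi_k^{x,x'}$ has conditional mean zero given those data.

The quenched density of $(X^-_{t_j})_j$ is $Z_k$ times a function of the same data. Each $\psi_j^{x,x'}$ with $j\ne k$ is also a function of them. Therefore $\Ex\psi_k=0$ and $\Ex\psi_j\psi_k=0$. In \eqref{e:ibp} we may also take $G$ to be the free energy $F$ of the first polymer, times that density divided by $Z_k$. Integrating over the positions gives $\Ex[\psi_kF]=\cos\vt\;\Ex\langle V_k,DF\rangle$, where $V_k:=V_k^{X^-_{t_k}}$. Since $\Var F\le CT^{2/3}$, Cauchy--Schwarz yields
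\begin{equation}\label{e:cr}
\sum_k\Ex\langle V_k,DF\rangle\le\PL\sqrt{n\eta}\;T^{1/3}\le\PL\,T^{5/6}.
\end{equation}

\step3 \emph{The left side of \eqref{e:cr}.} The quantity $\int\mu_{t_k+t}(y)Q_{y,t}[\varphi^x]\,dy$ does not depend on $t$. So, with $x=X^-_{t_k}$ and $y=X_{t_k+t}$,
\[
\Ex\langle V_k,DF\rangle=-\int\chi(t)\,\Ex\big[(Q_{y,t}-Q^-_{y,t})[\varphi^x]\big]\,dt .
\]
Interpolate linearly between $A^-$ and $A$. The derivative is a covariance of $\varphi^x$ with $A-A^-$, under a measure whose density with respect to $\mathbf P_y$ is $1+O_\prec(\e)$. By \eqref{e:A},
\[
(Q_{y,t}-Q^-_{y,t})[\varphi^x]=\mathcal I+O_\prec(\e)\big(\mathcal V(y)+\e\delta\big),\qquad\mathcal I:=\Cov_{\mathbf P_y}\big(\varphi^x(z),\,v(z_0)+\delta(I+I')\big).
\]
Note that $|\mathcal I|\le O_\prec(1)(\mathcal V(y)+\e\delta)$.

We now remove the dependence of $x,y$ on the noise in the slab. Let $\check\Pr$ be the law under which both polymers are sampled with that noise replaced by an independent copy, while $\mathcal I$ still uses the original. Consider the positions at the four times of Step 1 in slab $k$. The logarithm of their density ratio is a sum of differences of $\bH$ and of free energies. By Lemma \ref{l:slab} and \eqref{e:jen}, it is $O_\prec(\e)$ under both laws. The variable $\mathcal V(y)$ has the same law under both. Since $|f-f'|\le(f+f')|\log(f/f')|$,
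\[
|\Ex\mathcal I-\check\Ex\mathcal I|\le\PL\,\e\,(v_k(t)+\e\delta).
\]

Under $\check\Pr$, the slab noise is independent of $(x,y,v)$. The field $\zeta$ is centered and independent of $I'$, so the terms with $v$ and $I'$ have mean zero. Also $\mathbf P_y[I\mid z]=\e\zeta(z)$. Finally $\phi(z-x)=\phi(y-x)+O(|z-y|)$, and $z-y$ has size $\e^2$. Thus
\[
\check\Ex\mathcal I=\e\delta\big[\varrho(t/\eta)\,\Ex\phi(y-x)+O(\e^2)\big],\qquad\varrho(t/\eta):=\Ex\Var_{\mathbf P_y}\zeta(z).
\]
By scaling, $\varrho$ is a fixed function. It is strictly increasing, being the integral of $1-e^{-\lambda^2(t-\eta/4)}$ against the spectral measure of $\zeta$. So $-\int\chi(t)\varrho(t/\eta)\,dt=c_*\eta$ with $c_*>0$. By \eqref{e:A} we may replace $y$ by $X_{t_k}$ inside $\phi$, at cost $O_\prec(\e^2)$. Summing over $k$ and using \eqref{e:v},
\[
\sum_k\Ex\langle V_k,DF\rangle\ge n\eta\,\e\delta\Big[\frac{c_*}n\sum_k\Pr\big(|X_{t_k}-X^-_{t_k}|\le1\big)-\PL\,\e\Big].
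\]

\step4 \emph{Conclusion.} Comparing with \eqref{e:cr},
\[
\frac1n\sum_k\Pr\big(|X_{t_k}-X^-_{t_k}|\le1\big)\le\PL\Big(\e+\frac{T^{-1/6}}{\e\delta}\Big)\le\PL\Lambda^{-10}.
\]
For $u=t_k$, Jensen's inequality on $[x-\Lambda^{-1},x+\Lambda^{-1}]$ gives $\mu_u(x)\le\Lambda W(x)\mu_u([x-1,x+1])$. Here $W(x)\prec1$ by \eqref{e:exp}. By transfer and Cauchy--Schwarz,
\[
\Ex\int\mu_u\mu_u^-\le\PL\Lambda\,\Pr(|X_u-X_u^-|\le1)^{1/2}.
\]
Average over $k$ and $t_0$. The two remaining end intervals contribute $O_\prec(T^{4/5})$, by Lemma \ref{l:basic}(b) and Cauchy--Schwarz.
\end{proof}

\section{Low Wiener chaoses of the free energy}\label{s:noise}

In this section $F=H(0,0;0,T)$. Put $n=\lceil\Lambda^3\rceil$, $\ell=T/n$ and $s=\ell^{-1/3}$.

\begin{proposition}\label{p:ns}
For large $T$, $\Var(P_sF)\le T^{2/3}\Lambda^{-1/2}$.
\end{proposition}

The geometric input is the next lemma, proved in Appendix \ref{s:app}. It says that the noise in a time annulus around $t$ rules out most positions for $X_t$. Write $t_*=\min(t,T-t)$.

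\begin{lemma}\label{l:ann}
Fix a power $\PL_0$ of $\log T$. Let $1\le a\le b\le t_*/2$ and $|x|\le\PL_0t_*^{2/3}$. There is an event $\mathsf N_{a,b}(x,t)$ with the following properties.
\begin{enumerate}
\item It depends only on $\xi$ at times $u$ with $a\le|u-t|\le b$, and on auxiliary randomness chosen independently for each $(a,b,t)$.
\item Its probability is at most $\PL(a/b)^{2/3}$.
\item Let $X$ be the polymer in $\xi_\vt$, where $0\le\vt\sqrt b\le2a^{1/3}$. Then w.o.p., $|X_t-x|\le\PL_0a^{2/3}$ implies $\mathsf N_{a,b}(x,t)$.
\end{enumerate}
\end{lemma}

Let $\nu$ be the spectral measure of $F$ in time. It is the measure on finite sets $\mathcal S\subset[0,T]$ obtained by integrating the squared chaos kernels over space. Write $E_W$ for averaging over the noise at times in $W$. Then
\[
\nu(\mathcal S\cap W=\emptyset)=\|E_WF\|_2^2,\qquad \Var(P_sF)=\int_{\mathcal S\ne\emptyset}e^{-2s|\mathcal S|}\,d\nu .
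\]
Cut $[0,T]$ into blocks $I_1,\dots,I_n$ of length $\ell$, and let $\mathcal N$ be the number of blocks that $\mathcal S$ meets.

\begin{proof}[Proof of Proposition \ref{p:ns}]
Cut $\R$ into intervals $J$ of length $\PL\ell^{2/3}$. By Lemma \ref{l:basic}(c), we can choose this length so that w.o.p.\ $\osc_{I_i}X<|J|$ for all $i$. Let $\mathsf A_{i,J}$ be the event that $X$ visits $I_i\times J$. Then $\sum_J\Pr(\mathsf A_{i,J})\le C$. Intervals $J$ at distance more than $\PL t_*^{2/3}$ from $0$, for $t$ the midpoint of $I_i$, contribute negligibly to all sums below.

\step1 \emph{The influence of a block.} We claim that, for $P=P_s$ or $P=E_W$,
\begin{equation}\label{e:es}
\|(1-E_{I_i})PF\|_2^2\le\PL\,\ell^{2/3}\sum_J\|P\mu(\mathsf A_{i,J})\|_2^2+\text{negligible}.
\end{equation}
Resample the noise in $I_i\times J$, and mark the result by a check. By locality, $e^F(1-\mu(\mathsf A_{i,J}))$ does not change. Consider separately the case in which $\mu(\mathsf A_{i,J})$ and $\check\mu(\mathsf A_{i,J})$ are both at most $\frac12$. In either case
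\[
|F-\check F|\le2\big(1+|F-\check F|\big)\big(\mu(\mathsf A_{i,J})+\check\mu(\mathsf A_{i,J})\big).
\]
By Lemma \ref{l:basic}(a), $F-\check F\prec\ell^{1/3}$. The operator $P$ averages over a modification of the noise. Apply the last two bounds to the modified noise and take this average. Then \eqref{e:es} follows from the Efron--Stein inequality over $J$.

\step2 \emph{Few blocks are unlikely.} We claim that, for $2\le k\le n$,
\begin{equation}\label{e:few}
\nu(1\le\mathcal N\le k)\le\ell^{2/3}n^{1/3}(\PL k)^{1+\log_2k}.
\end{equation}
Take the set of indices of the blocks met by $\mathcal S$. Cut it at a largest gap, keep the part with fewer elements, and repeat. After $m\le\log_2k$ cuts a single index $i$ remains. Suppose the diameter before the $j$-th cut lies in $[2^{e_j},2^{e_j+1})$. Then the indices discarded at that cut are at distance between $2^{e_j}/k$ and $2^{e_j+1}$ from $i$.

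Let $t$ be the midpoint of $I_i$. It follows that $\mathcal S$ meets $I_i$ and avoids
\[
W:=\Big\{u:\ |u-t|\in[\ell,t_*/2]\setminus\bigcup_{j\le m}\big[\ell2^{e_j-1}/k,\ \ell2^{e_j+2}\big]\Big\}.
\]
For given $i$ and $(e_j)$, this event has $\nu$-measure $\|(1-E_{I_i})E_WF\|_2^2$. The set $W$ consists of at most $m+1$ annuli. The product of their ratios $a/b$ is at most $2(8k)^m\ell/t_*$.

Use Lemma \ref{l:ann} with $\vt=0$ and $x$ the center of $J$. W.o.p., $\mathsf A_{i,J}$ implies the events $\mathsf N_{a,b}(x,t)$ of all these annuli. These events are independent, and do not depend on the noise outside $W$. Hence, up to an error with negligible mean,
\[
E_W\mu(\mathsf A_{i,J})\le(\PL k)^{m+1}(\ell/t_*)^{2/3}.
\]
Use this for one of the two factors in the square in \eqref{e:es}. There are at most $\PL^{\log_2k}$ lists $(e_j)$, and $\sum_i(\ell/t_*)^{2/3}\le Cn^{1/3}$. This proves \eqref{e:few}.

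\step3 \emph{The averaged polymer is localized.} Let $k_0=\exp(C(\log\log T)^2)$, with $C$ large and allowed to grow. We claim that, for $1<i<n$,
\begin{equation}\label{e:loc}
\sum_J\|P_s\mu(\mathsf A_{i,J})\|_2^2\le\frac{k_0}\ell\,\Ex\int_{I_i}\!\int_\R(P_s\mu_t(x))^2\,dx\,dt+\text{negligible}.
\end{equation}
Let $\cos\vt=e^{-s}$, so $\vt\le2\sqrt s$. Put $m=\lceil\log^2T\rceil$ and $\tau=\ell/(2m)$. Define $b_0=\tau$ and $b_{j+1}=\max(1,(sb_j)^{3/2})$. Then $\ell/b_{j+1}=(\ell/b_j)^{3/2}$ until the sequence reaches $1$, which takes $O(\log\log T)$ steps. Each pair $(b_{j+1},b_j)$ satisfies the condition in Lemma \ref{l:ann}(c).

For $t\in I_i$, let $\mathcal A_t$ be the union of the intervals $[x,x+1)$ over the integers $|x|\le\PL_0t_*^{2/3}$ for which all the events $\mathsf N_{b_{j+1},b_j}(x,t)$ hold. Then w.o.p.\ the polymer in $\xi_\vt$ lies in $\mathcal A_t$ at time $t$. By independence, each point lies in $\mathcal A_t$ with probability at most $\PL^{C\log\log T}\tau^{-2/3}$. So $\Ex|\mathcal A_t\cap J^+|\le k_0/2$, where $J^+$ is $J$ together with its two neighbors.

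Take $m$ times $u_1,\dots,u_m\in I_i$ with spacing $2\tau$. The sets $\mathcal A_{u_j}$ are independent. So w.o.p.\ one of them has $|\mathcal A_{u_j}\cap J^+|\le k_0$. For that $j$, up to an error with negligible mean,
\[
P_s\mu(\mathsf A_{i,J})\le\int_{\mathcal A_{u_j}\cap J^+}P_s\mu_{u_j}\le\Big(k_0\int_{J^+}(P_s\mu_{u_j})^2\Big)^{1/2}.
\]
Square, bound the right side by the sum over $j$, sum over $J$, and average over $u_1$. This gives \eqref{e:loc}.

\step4 \emph{Conclusion.} Write $V=\Var(P_sF)$. The chaos expansion gives
\[
\int\mathcal Ne^{-2s|\mathcal S|}d\nu=\sum_i\|(1-E_{I_i})P_sF\|_2^2,\qquad\int|\mathcal S|e^{-2s|\mathcal S|}d\nu=e^{-2s}\,\Ex\iint(P_s\mu_t)^2 .
\]
Apply \eqref{e:es}, and apply \eqref{e:loc} for $1<i<n$. The first and last blocks contribute at most $\PL\ell^{2/3}$. Since $\ell^{-1/3}=s$,
\[
\int\mathcal Ne^{-2s|\mathcal S|}d\nu\le\PL k_0\int s|\mathcal S|e^{-2s|\mathcal S|}d\nu+\PL\ell^{2/3}\le k_1(V+\ell^{2/3}),
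\]
where $k_1=\exp(C(\log\log T)^2)$. In the last step we split the integral at $s|\mathcal S|=\log T$. By Markov's inequality, $V\le\nu(1\le\mathcal N\le2k_1)+\frac12(V+\ell^{2/3})$. Now \eqref{e:few} gives
\[
V\le T^{2/3}n^{-1/3}\exp(C(\log\log T)^4)\le T^{2/3}\Lambda^{-1/2}.\qedhere
\]
\end{proof}

\section{Proof of Theorems \ref{t:main} and \ref{t:path}}\label{s:end}

\begin{proof}[Proof of Theorem \ref{t:main}]
Each field converges to $\cL$, so the pair is tight. Let $(\cL_1,\cL_2)$ be a subsequential limit, and fix a time interval of length $\tau$. Scaling turns $(\beta_1,\beta_2)$ into $(\beta,1)$, and the interval into $[0,T]$, where
\[
\beta=1-\delta=\beta_1/\beta_2,\qquad T=\tau\beta_2^4,\qquad\delta T^{1/6}=\tau^{1/6}(\beta_2-\beta_1)\beta_2^{-1/3}.
\]

(a) Here $\beta\to1$, so the normalizations of the two fields agree asymptotically. By Proposition \ref{p:stab} and shear invariance, $\cL_1=\cL_2$ almost surely at each fixed point. The $C_0$ of the theorem is that of the proposition plus one. Continuity finishes the proof.

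(b) Here $\delta\ge\Lambda^{20}T^{-1/6}$ for large $T$. Let $f$ and $f^-$ be bounded smooth Lipschitz functions of finitely many values of $\fH_{\beta_2}$ and $\fH_{\beta_1}$ respectively, all across the fixed interval. With $s$ as in Section \ref{s:noise}, \eqref{e:ou} gives
\[
\Cov(f,f^-)=\Cov(P_sf,f^-)+\int_0^se^{-u}\,\Ex\langle Df,P_uDf^-\rangle\,du .
\]
Let $F_i$ and $F_j^-$ be the free energies involved. Their derivatives are nonnegative, and
\[
|Df|\le CT^{-1/3}\sum_iDF_i,\qquad|Df^-|\le C(\beta^4T)^{-1/3}\sum_jDF_j^- .
\]
Integrate \eqref{e:ou} over $[2s,\infty)$ and use the first of these bounds. We get $\Var(P_sf)\le CT^{-2/3}\Var(\sum_iP_sF_i)$. This tends to zero by Proposition \ref{p:ns} and shear invariance.

Since $s\le2\Lambda T^{-1/3}$, the integral term is at most $C\beta^{-1/3}\Lambda\,\mathcal O/T$. Here $\mathcal O$ is the largest expected overlap $\Ex\iint\mu\mu^-$, over these pairs of polymers and over $\vt\le2\sqrt s$.

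If $\beta\ge\Lambda^{-3}$, Proposition \ref{p:over} bounds this term by $\PL\Lambda^{-2}$. If $\beta<\Lambda^{-3}$, then Lemma \ref{l:basic}(b), scaling and Cauchy--Schwarz give $\beta\mathcal O\le\PL\sqrt{T\cdot\beta^4T}$. The term is then at most $\PL\beta^{2/3}\Lambda\le\PL\Lambda^{-1}$. In both cases $\Cov(f,f^-)\to0$.

So the sheets of $\cL_1$ and $\cL_2$ across any one time interval are independent. The pairs of sheets across disjoint intervals are independent too, as this holds before the limit. By metric composition, $\cL_1$ and $\cL_2$ are independent.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:path}]
The paths $L_\beta$ are tight by \cite[Theorem 1.7]{DZ}. Take a subsequential limit $(\cL,\gamma)$ of $(\fH_\beta,L_\beta)$. The quenched density of $L_\beta(t)$ is proportional to
\[
\exp\big(2^{-1/3}\beta^{4/3}[\fH_\beta(0,0;x,t)+\fH_\beta(x,t;0,1)]\big).
\]
By Laplace's method on compact sets, as in \cite[Section 4.2]{DZ}, $\gamma(t)$ maximizes $\cL(0,0;x,t)+\cL(x,t;0,1)$. So $\gamma$ is the almost surely unique geodesic of $\cL$ \cite[Theorem 12.1]{DOV}. Apply this to both temperatures and use Theorem \ref{t:main}.
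\end{proof}

\appendix
\section{Proof of Lemmas \ref{l:per} and \ref{l:ann}}\label{s:app}

\begin{proof}[Proof of Lemma \ref{l:per}]
Cut a period into intervals of length at most $T$, with one of them containing the tent of $\omega(\cdot-j_*)$. For each interval, extend the noise on the strip of width $L$ centered at it to a white noise on the line. Let $\cZ^\sharp(x,y)$ be the kernel in the noise attached to the interval containing $y$, and define $F^\sharp$ from it.

By locality, $\Ex|\cZ^{\rm per}-\cZ^\sharp|(x,y)$ is at most twice the mass of the Brownian paths that leave the strip. Outside probability $e^{-cT}$, both $|h(x)|$ and $|g(x)|$ are at most $T^{3/2}+|x|$. Integrating and using Markov's inequality,
\begin{equation}\label{e:sharp}
|e^F-e^{F^\sharp}|\le e^{-T^2}\quad\text{outside probability }Ce^{-cT},
\end{equation}
with or without the tent.

(a) Write $h(x)+g(y)=S(y)+h(x)-h(y)$. The bound \eqref{e:sup} holds for $\bH^\sharp$, and for $h(x)-h(y)$ by Brownian estimates. Against the parabola $(x-y)^2/2T$, these give
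\[
F^\sharp\le\gamma\max S-\beta^4T/24+O_\prec(T^{1/3}).
\]
On the exceptional event in \eqref{e:sharp}, the first moment of $e^F$ given $h,g$ suffices, as it bounds $\|\max(F,0)\|_q$ by $(qT)^C$.

For the lower bound, apply Jensen's inequality on the unit square at $(j_*,j_*)$. It remains to see that $\bH^{\rm per}+\beta^4T/24\prec T^{1/3}$ for $|x-y|\le1$. By locality and Proposition \ref{p:in}(b), $\bH^{\rm per}$ is within $1$ of $\bH^\sharp$ outside probability $e^{-cT^3}$. On that event we use the crude bound $\|\bH^{\rm per}\|_q\le qe^{CT}$. It follows from the Gaussian concentration argument of \cite{MF,HL}, whose only inputs are second moments of size $e^{CT}$.

(b) Use the same bounds. The pairs $(x,y)$ that are not both in the same tent contribute at most
\[
\exp\big(\beta(\max S+\omega(0))-\beta^4T/24+\PL T^{1/3}\big)
\]
w.o.p., where $\PL$ does not depend on $C_1$. For large $C_1$ this is much smaller than the contribution of the unit square at $(j_*,j_*)$. The tent has width $2T^{2/3}/\log^2T$. On it, $h$, $g$ and $\bH^\sharp$ oscillate by $o(T^{1/3})$ in probability. This gives the claim with $\bH_\beta^\sharp(j_*,0;j_*,T)$. Since $j_*$ is independent of the noise, we may translate it to $0$.
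\end{proof}

\begin{proof}[Proof of Lemma \ref{l:ann}]
We compare with stationary solutions, following \cite{CP}. Let $\rho=\PL_1b^{2/3}$ and $\lambda=4\rho/b$, where $\PL_1$ is a large power of $\log T$. Write $f(x,y)=f(y)-f(x)$. Let $\tilde\xi$ equal $\xi$ on the annulus, $\xi_\vt$ for $|u-t|>b$, and an auxiliary white noise for $|u-t|<a$.

Start the pair of Proposition \ref{p:in}(e), centered at $x$, at time $t-b$. Evolve it with $\tilde\xi$ to time $t$, and call the result $f^\pm$. Evolve an independent pair backward from $t+b$ to $t$. Add the forward and backward profiles to get $S^\pm$, and set
\[
M:=\max\Big(\max_{y\in[x,x+\rho]}S^-(x,y),\ \max_{y\in[x-\rho,x]}S^+(x,y)\Big),\qquad\mathsf N_{a,b}(x,t):=\{M\le\PL_2a^{1/3}\}.
\]
Here $\PL_2$ is another large power of $\log T$. Part (a) is clear.

The two maxima are independent by Proposition \ref{p:in}(e). Each is the maximum over $[0,\rho]$ of a Brownian motion with variance $2$ and drift $-2\lambda$. Such a maximum is at most $u$ with probability at most $Cu(\lambda+\rho^{-1/2})$. This gives (b).

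For (c), let $h$ be the profile at time $t$ from $(0,0)$ in $\tilde\xi$. Let $\tilde S$ be the sum of $h$ and the backward profile from $(0,T)$. Write $Z$ for the kernel from time $t-b$ to $t$. We use two facts about backward polymers at time $t-b$, each valid w.o.p.\ with quenched probability at least $\frac12$.

First, the polymer for $h$ from $x$ is to the right of $x-\rho$. This is Lemma \ref{l:basic}(c) after a shear, since $|x|b/t\le\PL_0b^{2/3}$.

Second, the polymer for $f^-$ from $x+\rho$ is to the left of $x-\rho$. Indeed, its log-density is a parabola of variance $b$ centered at $x-3\rho$, plus a Brownian motion, plus $\bH$, and \eqref{e:sup} applies. By monotonicity the same holds from every $y\le x+\rho$.

For $y\in[x,x+\rho]$ the ratio $Z(z,y)/Z(z,x)$ is nondecreasing in $z$. So the two facts give
\[
e^{h(x,y)}\ge\frac12\,\frac{Z(x-\rho,y)}{Z(x-\rho,x)}\ge\frac14\,e^{f^-(x,y)}.
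\]
The same argument applies on the left and to the backward profiles. Hence w.o.p.
\[
M\le\max_{|y-x|\le\rho}\tilde S(x,y)+\log16 .
\]

Let $S$ be the analogue of $\tilde S$ for $\xi_\vt$. By Lemma \ref{l:basic}(a) and (b), $S-\tilde S\prec a^{1/3}+\vt\sqrt b$ at each point. By Proposition \ref{p:in}(b), this holds uniformly for $|y-x|\le\rho$. Finally, with $\mu$ the polymer measure in $\xi_\vt$,
\[
S(x,y)=\log\mu_t(y)-\log\mu_t(X_t)+S(x,X_t).
\]
W.o.p.\ the first term is at most $\PL$, because $S$ oscillates by at most $\PL$ on unit intervals in this window. The second is at most $\log^3T$ w.o.p., because $X_t$ has density $\mu_t$ and $|X_t|\le T$. When $|X_t-x|\le\PL_0a^{2/3}$, the third is at most $\PL a^{1/3}$ w.o.p. So $M\le\PL_2a^{1/3}$ for large $\PL_2$.
\end{proof}

\end{document}
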